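\documentclass[a4paper]{amsart}
\usepackage{amsmath,amsthm,amssymb,mathrsfs,bbm,enumerate}
\usepackage[parfill]{parskip}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\cC}{\mathscr{C}}
\newcommand{\cD}{\mathscr{D}}
\newcommand{\cH}{\mathscr{H}}
\newcommand{\cN}{\mathscr{N}}
\newcommand{\cS}{\mathscr{S}}
\newcommand{\one}{\mathbbm{1}}
\newcommand{\rB}{\mathrm{B}}
\newcommand{\rF}{\mathrm{F}}
\newcommand{\rH}{\mathrm{H}}
\newcommand{\rT}{\mathrm{T}}
\newcommand{\rX}{\mathrm{X}}
\newcommand{\rY}{\mathrm{Y}}
\newcommand{\rZ}{\mathrm{Z}}
\newcommand{\V}{\mathbb{V}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\m}{\mathfrak{m}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\add}{add}
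\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[A recognition theorem for Soergel bimodules]{A recognition theorem for $2$-categories of Soergel bimodules}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We reconstruct the $2$-category of Soergel bimodules of a finite Coxeter system from its Grothendieck ring,
up to a nilpotent $2$-ideal and a Galois twist. As applications we characterize finite Coxeter systems and the
Kazhdan--Lusztig basis by the existence of a categorification, and we show that Hecke algebras with unequal parameters
have no categorification of this kind in characteristic zero.
\end{abstract}

\maketitle

\section{Introduction}\label{s0}

A theorem of Kazhdan and Wenzl (see \cite{KW}) recovers a rigid semisimple monoidal category with the fusion rules
of $SL_n$ from its Grothendieck ring, up to a parameter and a twist. The familiar uniqueness theorems of
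categorical representation theory (see e.g. \cite{CR,LW}) address a different question. They take a $2$-category as
given and describe the categories on which it acts.

The central example in the theory of finitary $2$-categories, developed by Mazorchuk and Miemietz in
\cite{MM1,MM2,MM3,MM4}, is the $2$-category of Soergel bimodules of a finite Coxeter system $(W,S)$. Its Grothendieck
ring is $\Z W$. In \cite[Subsection~6.4]{MM3} the $2$-categories attached to different Coxeter systems are compared
with each other, and their simple $2$-representations are the subject of \cite{MMMTZ}. This leaves open whether $\Z W$
has other categorifications, possibly with other bases and other $2$-representations, and whether other
finite groups have anything similar. Particular categorifications have been identified with Soergel bimodules,
starting with projective functors in \cite{So1,So2}, by using their specific construction. The closest abstract results
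known to us are \cite{AM}, on a single self-adjoint functor satisfying a polynomial relation, and
\cite[Theorem~13]{MM2}, which covers the group of order two.

Our main result, Theorem~\ref{thmmain}, answers both questions. Let $G$ be a finite group whose order is invertible
in the ground field, and let $S$ be a generating set of involutions. Let $\cC$ be a finitary $2$-category with
Grothendieck ring $\Z G$ in which each $1+s$, for $s\in S$, is the class of an indecomposable self-adjoint
$1$-morphism. Then $(G,S)$ is a Coxeter system, and $\cC$, modulo a canonical nilpotent $2$-ideal, is the
$2$-category of Soergel bimodules for a reflection representation of $G$. For a Weyl group there is just one such
representation. We do not assume a grading, an action of a polynomial ring, a formula for the dimensions of
morphism spaces, or any knowledge of the other indecomposable $1$-morphisms.

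It follows that, in characteristic zero, the Kazhdan--Lusztig basis is the only basis of $\Z W$ which can be categorified
in this way. For Weyl groups in characteristic $p$ not dividing $|W|$, the same holds for the $p$-canonical basis. The
simple transitive $2$-representations of a categorification are those of Soergel bimodules. There is no
categorification of this kind for a non-real reflection group generated by involutions, nor for a Hecke algebra whose
parameters are unequal on an irreducible factor. The theorem does not describe the nilpotent $2$-ideal, and it says
nothing about infinite Coxeter groups. Its assumption on the characteristic cannot be dropped.

Section~\ref{s1} collects what we need about finitary $2$-categories and Soergel bimodules. In Section~\ref{s2} we
find, in any categorification, analogues of the $1$-morphisms attached to longest elements, and we construct an action on
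modules over a local algebra. Section~\ref{s3} contains the main theorem and its proof. The key steps are to show that
this algebra is commutative and that $G$ acts on it by traces. Applications and examples are given in Section~\ref{s4}.

\section{Finitary $2$-categories and Soergel bimodules}\label{s1}

\subsection{Finitary $2$-categories}\label{s1.1}

We work over an algebraically closed field $\Bbbk$. All our $2$-categories have one object, so they are monoidal
categories, and a biequivalence is a monoidal equivalence. Such a $2$-category $\cC$ is {\em finitary} if it is
$\Bbbk$-linear, additive and idempotent split, its spaces of $2$-morphisms are finite dimensional, it has finitely many
indecomposable $1$-morphisms up to isomorphism, and the identity $1$-morphism $\one$ is indecomposable.

Horizontal composition is written as juxtaposition, as in $\rF\rH$, $\rF\varphi$ and $\varphi\rF$. Vertical composition is
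denoted by $\circ$. The split Grothendieck ring $[\cC]$ has a basis formed by the classes of the indecomposable
$1$-morphisms, and a $1$-morphism is determined up to isomorphism by its class. We write $\add\rF$ for the additive
closure of $\rF$, and $\rF^*$ for a left adjoint of $\rF$. A $1$-morphism $\rF$ is {\em self-adjoint} if there are
$\mathrm{ev}:\rF\rF\to\one$ and $\mathrm{coev}:\one\to\rF\rF$ satisfying the triangle identities.

A $2$-morphism is {\em radical} if none of its components between indecomposable summands is invertible.
A non-radical $2$-morphism with indecomposable target is a split epimorphism. One with indecomposable source is a split
monomorphism.

\subsection{The minimal quotient}\label{s1.2}

Let $\cN$ be the largest $2$-ideal of $\cC$ which consists of radical $2$-morphisms. It is nilpotent for
vertical composition. We call $\cC/\cN$ the {\em minimal quotient} of $\cC$. It has the same indecomposable
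$1$-morphisms and the same Grothendieck ring as $\cC$. Recall from \cite{MM4} that a non-zero finitary
$2$-representation is {\em simple transitive} if it has no non-zero proper $\cC$-stable ideals.

\begin{lemma}\label{lemsimple}
If every $1$-morphism of $\cC$ has a left adjoint, then $\cN$ annihilates every simple transitive $2$-representation.
\end{lemma}

\begin{proof}
Let $\mathbf{M}$ be such a $2$-representation. Let $\mathcal{I}_n$ be the ideal of $\mathbf{M}$ generated by all
$\varphi_X$, where $X\in\mathbf{M}$ and $\varphi$ lies in the vertical power $\cN^n$. This ideal is $\cC$-stable.
Take $\varphi:\rF\to\rF'$ in $\cN$, $\psi:\rH\to\rH'$ in $\cN^n$ and $g:\rH'Y\to\rF X$ in $\mathbf{M}$.
Let $u:\one\to\rF\rF^*$ be the unit and let $\tilde g:\rF^*\rH'Y\to X$ be adjoint to $g$. By naturality,
\begin{displaymath}
\varphi_X\circ g\circ\psi_Y=\rF'(\tilde g)\circ\big((\varphi\rF^*\rH')\circ(u\rH')\circ\psi\big)_Y .
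\end{displaymath}
Hence $\mathcal{I}_1\mathcal{I}_n\subset\mathcal{I}_{n+1}$. So $\mathcal{I}_1$ is nilpotent, hence proper, hence zero.
\end{proof}

\subsection{Reflection representations}\label{s1.3}

By a {\em reflection} we mean a linear involution whose $(-1)$-eigenspace is a line. For a Coxeter system $(W,S)$ we
denote by $m_{st}$ the order of $st$, and we set $W(q)=\sum_{w\in W}q^{\ell(w)}$. The following lemma is standard.

\begin{lemma}\label{lemrefl}
Let $(W,S)$ be a finite Coxeter system. Let $U$ be a finite dimensional complex $W$-module on which each $s\in S$ acts as a
reflection and each $st$ acts with order $m_{st}$. Then $U$ is the direct sum of a trivial module and, for
each irreducible factor of $W$, one Galois conjugate of the geometric representation of that factor.
\end{lemma}

\begin{proof}
Write $s(u)=u-\xi_s(u)\delta_s$. For $s\neq t$ the vectors $\delta_s$ and $\delta_t$ are independent, since otherwise
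$st$ would be unipotent and hence trivial. On the plane which they span, $st$ has determinant $1$ and order $m_{st}$.
Computing its trace gives
\begin{displaymath}
\xi_s(\delta_t)\xi_t(\delta_s)=2+\zeta+\zeta^{-1}
\end{displaymath}
for a primitive $m_{st}$-th root of unity $\zeta$. If $m_{st}=2$, then $s$ and $t$ commute and both factors vanish.

Each component of the Coxeter graph is a tree with at most one label outside $\{3,4,6\}$. So, after rescaling the
$\delta_s$, the block of the matrix $(\xi_s(\delta_t))$ belonging to a component is a Galois conjugate of
the matrix $(-2\cos(\pi/m_{st}))$. In particular it is invertible, and the $\delta_s$ are independent. They span the
required sum of Galois conjugates, and $W$ acts trivially on the quotient.
\end{proof}

Such a module $U$ is therefore faithful, and the only elements whose fixed space is a hyperplane are the conjugates of
elements of $S$. The coinvariant algebra of $U$ has Hilbert series $W(q)$, see \cite[Section~3.15]{Hu}.

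Assume that $|W|$ is invertible in $\Bbbk$. A {\em reflection representation} of $(W,S)$ is a faithful
finite dimensional $\Bbbk W$-module $\h$ with $\h^W=0$ on which each $s\in S$ acts as a reflection. Modules over $\Bbbk W$
correspond to complex modules by means of (Brauer) characters, and this correspondence preserves the dimension of the
fixed space of every subgroup. So Lemma~\ref{lemrefl} classifies the reflection representations, and they are reflection
faithful in the sense of \cite{So3}. A Weyl group has one reflection representation, the types $H_3$ and $H_4$ have two
each, and type $I_2(m)$ with $m\geq3$ has $\varphi(m)/2$.

\subsection{Soergel bimodules}\label{s1.4}

Fix a reflection representation $\h$. Let $R$ be its symmetric algebra and let $C=R/(R^W_+)$ be the coinvariant algebra.
For $I\subset S$ we write $R^I$ and $C^I$ for the invariants of $W_I$, and we set $e_I=\sum_{w\in W_I}w$.
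Let $\cH$ be the category of Soergel $R$-$R$-bimodules, that is, of sums of summands of tensor products of the
graded bimodules $R\otimes_{R^s}R$. We suppress grading shifts and allow morphisms of all degrees.
We use the following three facts.

\begin{enumerate}[(S1)]
\item The indecomposable objects of $\cH$ are indexed, up to shift, by $W$, and their classes form a basis of $\Z W$,
the Hecke algebra at $v=1$. The bimodule $R\otimes_{R^I}R$ lies in $\cH$ and has class $e_I$. See \cite{So3,Wi}.
\item The morphisms between tensor products of the $R\otimes_{R^s}R$ are generated, under sums and both compositions,
by multiplications with elements of $R$ and by morphisms to or from $R\otimes_{R^I}R$, where $|I|\leq 2$, whose other end is a
possibly empty tensor product of the $R\otimes_{R^s}R$ with $s\in I$. This follows from the light leaves theorem
of \cite{Li}, because the braid morphism for $s$ and $t$ factors through $R\otimes_{R^{\{s,t\}}}R$.
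\item For $X\in\cH$ and $U\subset W$, let $\Gamma_UX$ consist of the elements supported on the graphs of the
elements of $U$. Then $X^w=X/\Gamma_{W\setminus\{w\}}X$ is free over $R$. There are $p_w\in R$, independent of $X$, with the
following property: if $U$ is an upper set in the Bruhat order and $w$ is minimal in $U$, then the image of $\Gamma_UX$ in
$X^w$ is $X^wp_w$. See \cite[Section~6, in particular Theorem~6.6]{So3}.
\end{enumerate}

Let $\cS_\h$ be the $2$-category of sums of summands of tensor products of the ungraded $C$-$C$-bimodules
$C\otimes_{C^s}C$, with all bimodule maps as $2$-morphisms. The bimodules $C\otimes_{C^s}C$ are
indecomposable, being cyclic. They are self-adjoint, since $C^s\subset C$ is a Frobenius extension. The functor
$X\mapsto\overline{X}=X\otimes_RC$ from $\cH$ to $\cS_\h$ is monoidal. The next result is essentially due to Soergel; we
include a proof which applies in our generality.

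\begin{lemma}\label{lemred}
For $X,Y\in\cH$ we have $\Hom(\overline{X},\overline{Y})=\Hom(X,Y)\otimes_RC$. Consequently, $\cS_\h$ is finitary,
$[\cS_\h]=\Z W$, and $C\otimes_{C^I}C$ has class $e_I$.
\end{lemma}

\begin{proof}
By adjunction we may take $Y=R$. Applying (S3) to $R\otimes_{R^W}R$, we find elements
$P_w\in\Gamma_{\geq w}(R\otimes_{R^W}R)$ which restrict to $p_w$ on the graph of $w$. Then
$P_wX\subset\Gamma_{\geq w}X$, and the image of $P_wX$ in $X^w$ is $X^wp_w$. Induction on $|U|$ gives
$\Gamma_UX=\sum_{w\in U}P_wX$ for every upper set $U$.

Take $U=W\setminus\{1\}$. For $w\neq1$ the element $P_w$ vanishes on the diagonal, so it annihilates the bimodules
$R$ and $C$. Hence every bimodule map from $X$ to $R$ or to $C$ factors through the free $R$-module $X^1$. This proves
the formula. It shows that the indecomposable objects of $\cH$ give indecomposable graded $C$-$C$-bimodules which are pairwise
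non-isomorphic up to shift. They remain so when the grading is forgotten, by \cite{GG}. Now use (S1).
\end{proof}

\section{Categorifications of group rings}\label{s2}

\subsection{Definition}\label{s2.1}

From now on $G$ is a finite group whose order is invertible in $\Bbbk$, and $S$ is a non-empty set of involutions which
generates $G$. In particular, $\operatorname{char}\Bbbk\neq2$. For $I\subset S$ we denote by $G_I$ the subgroup
generated by $I$ and by $e_I\in\Z G$ the sum of its elements.

A {\em categorification} of $(G,S)$ is a finitary $2$-category $\cC$, together with a ring isomorphism $[\cC]\cong\Z G$,
such that for each $s\in S$ the element $1+s$ is the class of an indecomposable self-adjoint $1$-morphism $\rB_s$.

Fix such a $\cC$. A {\em word} is a composite of $1$-morphisms of the form $\rB_s$. Let $\cC_I$ be the additive closure
of the words in the $\rB_s$ with $s\in I$. Each $1$-morphism of $\cC_I$ has both adjoints in $\cC_I$. Since the elements
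$1+s$ generate the ring $\Z G$, we have $\cC_S=\cC$.

\subsection{Absorbing $1$-morphisms}\label{s2.2}

The following statement is a special case of the theory of cell $2$-representations, see \cite{MM1} and
\cite[Theorem~2]{KMMZ}. We give a direct proof.

\begin{proposition}\label{proptop}
Let $\cD$ be a finitary $2$-category in which every $1$-morphism has both adjoints. Let $\rT$ be an indecomposable
$1$-morphism such that $\rF\rT\cong\rT^{\oplus d(\rF)}$ and $\rT\rF\in\add\rT$ for all $\rF$. Then
$\rT^*\cong\rT$, and there are a local algebra $A$ of dimension $d(\rT)$ and a $\Bbbk$-linear monoidal functor
$\V$ from $\cD$ to $A$-$A$-bimodules with the following properties.
\begin{enumerate}[$($a$)$]
\item\label{top.1} The bimodule $\V(\rF)$ is free of rank $d(\rF)$ on each side.
\item\label{top.2} We have $\V(\rT)\cong A\otimes_\Bbbk A$.
\item\label{top.3} We have $\V(\varphi)=0$ if and only if $\rT\varphi\rT$ is radical.
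\end{enumerate}
\end{proposition}

\begin{proof}
Taking adjoints shows that $\rT^*\rF\in\add\rT^*$ for all $\rF$. The $1$-morphism $\rT^*\rT$ is non-zero and lies in
both $\add\rT$ and $\add\rT^*$. Hence $\rT^*\cong\rT$ and $n:=d(\rT)>0$.

Set $\mathcal{T}=\add\rT$. We regard finite dimensional right modules over the local algebra $\End(\rT)$ as contravariant
functors on $\mathcal{T}$. The formula $(\rF N)(\rY)=N(\rF^*\rY)$ defines an action of $\cD$ on these modules by exact
functors. Let $L$ be the simple module. For a morphism $f$ in $\mathcal{T}$, let $\rk f$ be the rank of $L(f)$. Then $f$ is
isomorphic to the direct sum of the identity of $\rT^{\oplus\rk f}$ and a radical morphism.

Let $\mathcal{I}$ be the ideal of all $f$ in $\mathcal{T}$ with $\rk(\rT f)=0$. It is proper, and it is $\cD$-stable
because $\rT\rF\in\mathcal{T}$. So $\cD$ acts by exact functors on the modules annihilated by $\mathcal{I}$. These are the
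left modules over the local algebra $A=(\End(\rT)/\mathcal{I})^{\mathrm{op}}$. By adjunction, the action on projective
$A$-modules is the action on $\mathcal{T}/\mathcal{I}$. Let $\V(\rF)$ be the bimodule representing $\rF$. As a left module it is
$A^{\oplus d(\rF)}$. As a right module it is projective by exactness, hence free, and it has the same rank.
This gives \eqref{top.1}. Further, $\V(\varphi)=0$ if and only if $\varphi\rT\in\mathcal{I}$, which is \eqref{top.3}.

For $f$ in $\mathcal{T}$ write $\rT f\cong\mathrm{id}\oplus f'$ with $f'$ radical. Since $\rT\rT\cong\rT^{\oplus n}$, we have
\begin{displaymath}
n\rk(\rT f)=\rk(\rT\rT f)=n\rk(\rT f)+\rk(\rT f').
\end{displaymath}
Hence $f'\in\mathcal{I}$. Applying this to a projective presentation of the $A$-module $L$, we see that
$\rT L$ is a projective $A$-module.

The restriction of $\Hom({}_-,\one)$ to $\mathcal{T}$ is non-zero, so it surjects onto $L$. Applying $\rT$, we get a
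surjection from $\Hom({}_-,\rT)$ onto $\rT L$. So $\rT L$ is cyclic. Its dimension is $\dim L(\rT\rT)=n$. Therefore
$\rT L\cong A$ and $\dim A=n$. By Nakayama's lemma, $\V(\rT)$ is a cyclic bimodule. It has dimension $n^2$, and
\eqref{top.2} follows.
\end{proof}

We will repeatedly use one consequence of the triangle identities. If $\rF^*\cong\rF$ and $d(\rF)>0$, then
$\V(\rF)\otimes_A{}_-$ is exact and faithful. Hence $\V$ sends the counit $\rF\rF\to\one$ to a surjection and the unit
$\one\to\rF\rF$ to an injection.

\subsection{A single generator}\label{s2.3}

Fix $s\in S$ and write $\rB=\rB_s$. From $(1+s)^2=2(1+s)$ we get $\rB\rB\cong\rB\oplus\rB$.

\begin{lemma}\label{lemdots}
There are $\varepsilon_s:\rB\to\one$ and $\eta_s:\one\to\rB$ such that, with $\alpha_s=\varepsilon_s\circ\eta_s$,
the following holds.
\begin{enumerate}[$($a$)$]
\item\label{dots.1} Both $\varepsilon_s\rB$ and $\rB\varepsilon_s$ are split epimorphisms, and both $\eta_s\rB$ and $\rB\eta_s$
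are split monomorphisms.
\item\label{dots.2} The endomorphism $\alpha_s$ is nilpotent, and $\rB\alpha_s\rB$ is not radical.
\end{enumerate}
\end{lemma}

\begin{proof}
Apply Proposition~\ref{proptop} to $\add(\one\oplus\rB)$ and $\rT=\rB$. The algebra we obtain is $D=\Bbbk[x]/(x^2)$.
Denote the functor by $\V_s$, so that $\V_s(\rB)=D\otimes D$. The counit and the unit each have two components with respect to
$\rB\rB\cong\rB\oplus\rB$. As $D$ is local, the counit has a component $\varepsilon_s$ with $\V_s(\varepsilon_s)$ surjective.
As $D$ has simple socle, the unit has a component $\eta_s$ with $\V_s(\eta_s)$ injective.

A radical endomorphism of $\rB$ acts on $D\otimes D$ as multiplication by a nilpotent element. So it has image in the
radical and it kills the socle. The maps $\V_s(\varepsilon_s\rB)$ and $\V_s(\rB\varepsilon_s)$ are surjective, and the maps
$\V_s(\eta_s\rB)$ and $\V_s(\rB\eta_s)$ are injective. Hence none of these four $2$-morphisms is radical, which proves
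\eqref{dots.1}.

The element $\V_s(\eta_s)(1)$ commutes with $x$, so it equals $c(x\otimes1+1\otimes x)+c'x\otimes x$ with
$c,c'\in\Bbbk$. Injectivity gives $c\neq0$. The element $u=\V_s(\varepsilon_s)(1\otimes1)$ is invertible. Thus
$\V_s(\alpha_s)$ is multiplication by $2cux$, which is non-zero and not invertible. Claim \eqref{dots.2} now follows from
the locality of $\End(\one)$ and Proposition~\ref{proptop}\eqref{top.3}.
\end{proof}

\begin{lemma}\label{lemdesc}
If $\rY$ is an indecomposable summand of $\rB\rX$ for some $\rX$, then $\rB\rY\cong\rY\oplus\rY$. The same holds with the
order of composition reversed.
\end{lemma}

\begin{proof}
For indecomposable $\rZ$ and $\rZ'$, let $q_{\rZ,\rZ'}$ be the multiplicity of $\rZ$ in $\rB\rZ'$. The $2$-morphism
$\varepsilon_s\rY$ is a direct summand of $\varepsilon_s\rB\rX$, so it is a split epimorphism. Similarly, $\eta_s\rY$ is a
split monomorphism. If $q_{\rY,\rY}$ were equal to $1$, their composite $\alpha_s\rY$ would be invertible. Since it is
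nilpotent, we get $q_{\rY,\rY}\geq2$.

Suppose that $\rZ\not\cong\rY$ and $q_{\rZ,\rY}>0$. The same argument gives $q_{\rZ,\rZ}\geq2$. Counting copies of $\rZ$ in
$\rB\rB\rY\cong\rB\rY\oplus\rB\rY$, we obtain
\begin{displaymath}
2q_{\rZ,\rY}\geq q_{\rZ,\rZ}q_{\rZ,\rY}+q_{\rZ,\rY}q_{\rY,\rY}\geq4q_{\rZ,\rY},
\end{displaymath}
a contradiction. So $\rB\rY\in\add\rY$ and $q_{\rY,\rY}^2=2q_{\rY,\rY}$. The reversed statement is proved symmetrically.
\end{proof}

\subsection{Parabolic $1$-morphisms}\label{s2.4}

\begin{lemma}\label{lempar}
For every non-empty $I\subset S$ there is an indecomposable $\rB_I\in\cC_I$ with class $e_I$. For all $\rF\in\cC_I$, both
$\rF\rB_I$ and $\rB_I\rF$ lie in $\add\rB_I$. Moreover, $\rB_I^*\cong\rB_I$.
\end{lemma}

\begin{proof}
The element $\frac{1}{2|I|}\sum_{s\in I}(1+s)$ is a probability measure on $G_I$ whose support generates $G_I$ and
contains $1$. Its powers converge to $e_I/|G_I|$. Hence $e_I=\sum_\rX r_\rX[\rX]$, where $\rX$ runs through a set of
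indecomposable $1$-morphisms of $\cC_I$ and all $r_\rX$ are positive. The $r_\rX$ are integers because $e_I\in\Z G$.

For $s\in I$ we have $(1+s)e_I=2e_I=e_I(1+s)$. By Lemma~\ref{lemdesc}, each of these $\rX$ satisfies
$s[\rX]=[\rX]=[\rX]s$. Therefore
\begin{displaymath}
e_I[\rX]=|G_I|\,[\rX]=[\rX]e_I.
\end{displaymath}
By positivity, a product $[\rX'][\rX]$ of two of them is a multiple of both $[\rX]$ and $[\rX']$. So it vanishes if
$\rX\not\cong\rX'$, and each $r_\rX[\rX]/|G_I|$ is a non-zero idempotent of $\Q G$.

Let $\tau:\Q G\to\Q$ be the coefficient of $1$. It is a positive multiple of the trace on the regular representation, so it is
positive on non-zero idempotents. Hence each $\tau([\rX])$ is a positive integer. The equality
$\sum_\rX r_\rX\tau([\rX])=\tau(e_I)=1$ shows that there is only one $\rX$ and that $r_\rX=1$. This proves the first claim.
The second claim holds for words and hence for all $\rF\in\cC_I$. The last one follows from Proposition~\ref{proptop}.
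\end{proof}

\section{The recognition theorem}\label{s3}

\subsection{The main result}\label{s3.1}

\begin{theorem}[Recognition theorem for Soergel bimodules]\label{thmmain}
Let $G$ be a finite group whose order is invertible in $\Bbbk$, and let $S$ be a non-empty generating set of involutions.
\begin{enumerate}[$($a$)$]
\item\label{main.1} The pair $(G,S)$ has a categorification if and only if it is a Coxeter system.
\item\label{main.2} Let $\cC$ be a categorification of $(G,S)$. Then there is a reflection representation $\h$, unique up to
isomorphism, for which there is a $\Bbbk$-linear biequivalence $\cC/\cN\to\cS_\h$ sending each $\rB_s$ to $C\otimes_{C^s}C$.
\end{enumerate}
\end{theorem}

By Subsection~\ref{s1.4}, $\cS_\h$ is a categorification of the Coxeter system $(W,S)$. This proves the ``if'' part of
\eqref{main.1}. For the rest of the section, let $\cC$ be any categorification of $(G,S)$.

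We apply Proposition~\ref{proptop} to $\cC$ and $\rT=\rB_S$. Here $d$ is the augmentation of $\Z G$. We obtain a local
algebra $A$ of dimension $|G|$ and a monoidal functor $\V$. Let $\m$ be the maximal ideal of $A$ and let $L=A/\m$. Set
$M_s=\V(\rB_s)$. This bimodule is free of rank $2$ on each side. The map $\V(\alpha_s)$ is multiplication by a
central nilpotent element $a_s\in A$.

\subsection{The algebra $A$ is commutative}\label{s3.2}

\begin{lemma}\label{lemcomm}
\begin{enumerate}[$($a$)$]
\item\label{comm.1} We have $a_s\notin\m^2$, and there is $z_s\in M_s$ such that $z_s$ and $a_sz_s$ form a basis of
$M_s$ as a right $A$-module.
\item\label{comm.2} The algebra $A$ is commutative.
\end{enumerate}
\end{lemma}

\begin{proof}
By Lemma~\ref{lemdots}, one component of $\rB_s\alpha_s\rB_s$ is an automorphism of $\rB_s$. So this $2$-morphism
induces a non-zero endomorphism of $M_s\otimes_AM_s\otimes_AL$. Therefore $a_s$ acts as a non-zero nilpotent operator on the
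two-dimensional module $M_s\otimes_AL$. As $\m^2$ annihilates this module, \eqref{comm.1} follows from Nakayama's lemma.

Choose a word $\rB_{s_1}\cdots\rB_{s_n}$ which has $\rT$ as a summand, and consider the $A$-module
\begin{displaymath}
N=M_{s_1}\otimes_A\cdots\otimes_AM_{s_n}\otimes_AL .
\end{displaymath}
It has $\V(\rT)\otimes_AL\cong A$ as a summand, so it is faithful. Let $x_j$ be the operator on $N$ given by left
multiplication with the central element $a_{s_j}$ on the $j$-th factor. The $x_j$ commute with each other and with the action
of $A$. Let $E$ be the commutative subalgebra of $\End_\Bbbk(N)$ which they generate. By \eqref{comm.1}, the vector
$z_{s_1}\otimes\cdots\otimes z_{s_n}\otimes1$ generates $N$ over $E$. Hence $E$ is its own centralizer in $\End_\Bbbk(N)$,
and $A$ embeds into $E$.
\end{proof}

\subsection{The algebra $A$ is a coinvariant algebra}\label{s3.3}

For $\rF\in\cC$ and $b\in A$, let $\tr_\rF(b)\in A$ be the trace of left multiplication by $b$ on the free right
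$A$-module $\V(\rF)$. This makes sense by Lemma~\ref{lemcomm}. Set $\sigma_s=\tr_{\rB_s}-\mathrm{id}_A$ and
$A_s=\{b\in A: bz_s=z_sb\}$. The latter is a subalgebra of $A$.

\begin{lemma}\label{lemquad}
There is $\delta_s\in\m\setminus\m^2$ with $\delta_s^2\in A_s$ such that the following holds.
\begin{enumerate}[$($a$)$]
\item\label{quad.1} The elements $1$ and $\delta_s$ form a basis of $A$ over $A_s$, and $M_s\cong A\otimes_{A_s}A$.
\item\label{quad.2} The map $\sigma_s$ is the algebra automorphism of $A$ which fixes $A_s$ and sends $\delta_s$ to
$-\delta_s$. It acts on $\m/\m^2$ as a reflection.
\item\label{quad.3} The element $a_s$ is the product of $\delta_s$ and a unit.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $z=z_s$ and $a=a_s$. Since $\varepsilon_s\rB_s$ is a split epimorphism, the map $\V(\varepsilon_s):M_s\to A$ is
surjective. As $z$ generates the bimodule $M_s$, its image is a unit. After multiplying by the inverse of this unit we get
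a bimodule map $\pi:M_s\to A$ with $\pi(z)=1$.

Let $b\in A$ and write $bz=zu+azv$ with $u,v\in A$. The element $b\otimes1-1\otimes u-a\otimes v$ of the commutative algebra
$A\otimes A$ annihilates $z$. Hence it annihilates $M_s$, and also $M_s\otimes_AM_s\cong M_s\oplus M_s$. Applying it to
$z\otimes z$ gives
\begin{displaymath}
z\otimes(uz-zu)+az\otimes(vz-zv)=0 .
\end{displaymath}
So $u,v\in A_s$. Applying $\pi$ to $bz=zu+azv$, we get $b=u+av$. Conversely, if $u+av=0$ with $u,v\in A_s$, then
$zu+azv=0$ and hence $u=v=0$. Thus $1$ and $a$ form a basis of $A$ over $A_s$. The surjection
$A\otimes_{A_s}A\to M_s$ sending $1\otimes1$ to $z$ is then bijective, by comparison of dimensions.

It follows that $\tr_{\rB_s}$ is the trace of the quadratic extension $A_s\subset A$. Set
$\delta_s=a-\frac12\tr_{\rB_s}(a)$. This element is nilpotent and has trace zero, so $\delta_s^2\in A_s$. We obtain
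\eqref{quad.1} and the description of $\sigma_s$. The $(-1)$-eigenspace of $\sigma_s$ in $\m$ is $\delta_sA_s$, and
its intersection with $\m^2$ is $\delta_s(\m\cap A_s)$. This proves \eqref{quad.2} and shows that $\delta_s\notin\m^2$.

Finally, $\V(\eta_s)(1)\in A\otimes_{A_s}A$ commutes with $\delta_s$. A computation in the basis $1\otimes1$,
$\delta_s\otimes1$ shows that it is a multiple of $\delta_s\otimes1+1\otimes\delta_s$. Hence $a_s\in\delta_sA$. As
$a_s\notin\m^2$, claim \eqref{quad.3} follows.
\end{proof}

\begin{proposition}\label{propcoinv}
There is a faithful $\Bbbk G$-module $\h$ with $\h^G=0$, on which each $s\in S$ acts as a reflection, such that
$A$ is isomorphic to the coinvariant algebra $C$ of $\h$ and $A_s$ corresponds to $C^s$. Moreover, the map
$\V:\End(\one)\to A$ is surjective.
\end{proposition}

\begin{proof}
The map $\tr_\rF$ is additive in $\rF$. Computing with a product basis of $\V(\rF)\otimes_A\V(\rH)$ gives
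$\tr_{\rF\rH}=\tr_\rH\circ\tr_\rF$. So we have a ring anti-homomorphism $\Z G\to\End_\Bbbk(A)$ which sends $s$ to
$\sigma_s$. Composing it with inversion in $G$, we obtain an action of $G$ on $A$ in which $s$ acts as $\sigma_s$. By
Lemma~\ref{lemquad}, this is an action by algebra automorphisms.

The element $e_S$ acts as $\tr_\rT$. Since $\V(\rT)\cong A\otimes A$, the map $\tr_\rT$ takes values in $\Bbbk$. As $|G|$ is
invertible, we get $A^G=\Bbbk$.

Choose a $G$-stable complement $\h$ to $\m^2$ in $\m$. Then $\h^G=0$, and each $s$ acts on $\h$ as a reflection. The
equivariant map $R=\mathrm{Sym}(\h)\to A$ is surjective. It sends $R^G_+$ into $\m\cap A^G=0$, so $A$ is a quotient of
$C=R/(R^G_+)$. Let $\overline{G}$ be the image of $G$ in $GL(\h)$. It is generated by reflections and its order is
invertible, so $\dim C=|\overline{G}|$ by Chevalley's theorem (see \cite[Ch.~V, \S5]{Bo}). Therefore
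\begin{displaymath}
|G|=\dim A\leq\dim C=|\overline{G}|\leq|G|.
\end{displaymath}
Hence $\h$ is faithful and $A\cong C$. The subalgebra $A_s$ is the fixed ring of $\sigma_s$, so it corresponds to $C^s$.

The group $G$ acts trivially on the quotient of $\m/\m^2$ by the span of the images of the $\delta_s$. As $\h^G=0$, this
quotient is zero. By Lemma~\ref{lemquad}\eqref{quad.3}, the $a_s$ therefore span $\m/\m^2$, and so they generate $A$.
\end{proof}

\subsection{The pair $(G,S)$ is a Coxeter system}\label{s3.4}

The argument of this subsection runs Solomon's derivation of the Poincar\'e polynomial in \cite{Sol} backwards.

\begin{proposition}\label{propcox}
The pair $(G,S)$ is a Coxeter system.
\end{proposition}

\begin{proof}
Let $U$ be the complex $G$-module with the same (Brauer) character as $\h$. It is faithful, and $S$ acts on it by reflections.
Denote its determinant character by $\det$.

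By Lemma~\ref{lemdesc}, the subspace $(1+s)\Q G$ is spanned by the classes of those indecomposable $\rX$ which satisfy
$\rB_s\rX\cong\rX\oplus\rX$. Let $\mathrm{Des}(\rX)$ be the set of all $s$ with this property. Then
$e_I\Q G=\bigcap_{s\in I}(1+s)\Q G$ is spanned by the classes of those $\rX$ for which $I\subset\mathrm{Des}(\rX)$.

For $J\subset S$, consider the complex of right $G_J$-modules
\begin{displaymath}
\cdots\longrightarrow\bigoplus_{I\subset J,\ |I|=2}e_I\Q G_J\longrightarrow
\bigoplus_{I\subset J,\ |I|=1}e_I\Q G_J\longrightarrow\Q G_J ,
\end{displaymath}
whose differentials are the inclusions, taken with the simplicial signs. After tensoring over $\Q G_J$ with $\Q G$, it becomes the
direct sum, over all indecomposable $\rX$, of the augmented chain complexes of the simplices on the sets
$\mathrm{Des}(\rX)\cap J$. So it is exact except at the last term. The cokernel there is generated by one vector which
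each $s\in J$ negates, so it is $\det$. Consequently, every finite dimensional complex $G_J$-module $N$ satisfies
\begin{equation}\label{eqalt}
\sum_{I\subset J}(-1)^{|I|}\dim N^{G_I}=[N:\det].
\end{equation}

Let $P_J(q)$ be the Hilbert series of the coinvariant algebra of $G_J$ on $U$, and let $\nu$ be its degree. The
$G_I$-invariants in this algebra have Hilbert series $P_J/P_I$. The character $\det$ occurs in it once, in the top degree
$\nu$, and the top degree component is one-dimensional (see \cite[Ch.~V, \S5]{Bo}). Applying \eqref{eqalt} in each degree, we get
\begin{equation}\label{eqsol}
\sum_{I\subset J}\frac{(-1)^{|I|}}{P_I(q)}=\frac{q^{\nu}}{P_J(q)} .
\end{equation}

Let $W_J$ be the Coxeter group on $J$ in which $m_{st}$ is the order of $st$ in $G$. We prove by induction on $n=|J|$ that
$W_J$ is finite. By Lemma~\ref{lemrefl}, its finiteness implies that $W_J\to G_J$ is an isomorphism and that
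$P_J(q)=W_J(q)$. For $n\leq2$ there is nothing to prove.

Suppose that $n\geq3$ and that $W_J$ is infinite. Then $\sum_{I\subset J}(-1)^{|I|}/W_I(q)=0$ by
\cite[Section~5.12]{Hu}. By induction, the terms with $I\neq J$ agree with those in \eqref{eqsol}. Hence
\begin{displaymath}
W_J(q)=\frac{P_J(q)}{1-(-1)^nq^{\nu}} .
\end{displaymath}
So $W_J$ has exactly $1+(-1)^n\leq2$ elements of length $\nu$, where $\nu\geq1$.

On the other hand, for $s\in J$ the subgroup $W_{J\setminus\{s\}}$ is finite. So there are infinitely many shortest
representatives of the cosets $wW_{J\setminus\{s\}}$. The set of these representatives is closed under deleting the first letter of
a reduced expression, and hence it contains an element of length $\nu$. The right descent set of this element is $\{s\}$.
We have thus found $n\geq3$ distinct elements of length $\nu$, a contradiction.
\end{proof}

This proves Theorem~\ref{thmmain}\eqref{main.1}. It also shows that $\h$ is a reflection representation in the sense of
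Subsection~\ref{s1.3}. We now write $W$ for $G$ and identify $A$ with $C$.

\subsection{The functor $\V$ is full}\label{s3.5}

By Lemma~\ref{lemquad} and Proposition~\ref{propcoinv}, we have $\V(\rB_s)\cong C\otimes_{C^s}C$. So $\V$ takes values in
$\cS_\h$. It induces the identity map of $\Z W$ on Grothendieck rings, as it fixes each $1+s$. In particular,
$\V(\rB_I)\cong C\otimes_{C^I}C$ by Lemmas~\ref{lemred} and~\ref{lempar}.

\begin{proposition}\label{propfull}
The functor $\V:\cC\to\cS_\h$ is full.
\end{proposition}

\begin{proof}
Call a pair $(\rF,\rH)$ {\em good} if $\V$ maps $\Hom(\rF,\rH)$ onto $\Hom(\V(\rF),\V(\rH))$. The pair $(\one,\one)$ is good by
Proposition~\ref{propcoinv}. Hence the image of any $\Hom(\rF,\rH)$ is closed under multiplication by $C$.

Let $I\subset S$ be non-empty. The $C$-module of bimodule maps $C\otimes_{C^I}C\to C$ is free of rank one, and every surjective
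map generates it. The counit $\rB_I\rB_I\to\one$ is sent by $\V$ to a surjection. We have $\rB_I\rB_I\in\add\rB_I$, and $C$ is
local. So one component $\rB_I\to\one$ of the counit is sent to a surjection. Thus $(\rB_I,\one)$ is good.

For $\rF\in\cC_I$ we have the adjunction isomorphisms
\begin{displaymath}
\Hom(\rB_I,\rF)\cong\Hom(\rF^*\rB_I,\one)\quad\text{ and }\quad\Hom(\rF,\rB_I)\cong\Hom(\rB_I^*,\rF^*).
\end{displaymath}
They are compatible with $\V$, since $\V$ is monoidal. As $\rF^*\rB_I\in\add\rB_I$, the first one shows that $(\rB_I,\rF)$ is
good for all $\rF\in\cC_I$. As $\rB_I^*\cong\rB_I$, the second one then shows that $(\rF,\rB_I)$ is good.

So the image of $\V$ contains the reductions of all the generating morphisms listed in (S2). By Lemma~\ref{lemred}, every pair
of words is good. The claim follows by passing to sums and summands.
\end{proof}

We can now finish the proof of Theorem~\ref{thmmain}\eqref{main.2}. Since $\V$ is full and idempotents lift, $\V$ is
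essentially surjective, and it sends each indecomposable $1$-morphism to an indecomposable one or to zero. The second case
does not occur, because $\V$ induces an isomorphism of Grothendieck rings. Hence the kernel of $\V$ consists of radical
$2$-morphisms and is contained in $\cN$. Conversely, if $\varphi\in\cN$, then $\rT\varphi\rT$ is radical, and so
$\V(\varphi)=0$ by Proposition~\ref{proptop}\eqref{top.3}. Thus $\V$ induces the required biequivalence.

It remains to recover $\h$ from $\cS_\h$ and its $1$-morphisms $\rB_s$. We have $C=\End(\one)$ and
$C^s=\{b\in C:b\rB_s=\rB_sb\}$. The element $s$ acts on $C$ as the trace of the extension $C^s\subset C$ minus the identity.
This determines the $W$-module $\m/\m^2\cong\h$, and the proof is complete.\qed

\section{Applications and examples}\label{s4}

\subsection{Canonical bases}\label{s4.1}

Goertzen and Williamson study in \cite{GW} how far the Kazhdan--Lusztig basis is determined by positivity conditions.
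The existence of a categorification determines it completely.

\begin{corollary}\label{corbasis}
Let $\cC$ be a categorification of $(W,S)$. Consider the basis of $\Z W$ formed by the classes of its indecomposable $1$-morphisms.
\begin{enumerate}[$($a$)$]
\item If $\operatorname{char}\Bbbk=0$, then this is the Kazhdan--Lusztig basis at $v=1$.
\item If $W$ is a Weyl group and $\operatorname{char}\Bbbk=p$ does not divide $|W|$, then this is the $p$-canonical basis at $v=1$.
\end{enumerate}
\end{corollary}

\begin{proof}
By Theorem~\ref{thmmain} and Lemma~\ref{lemred}, the basis is given by the indecomposable Soergel bimodules for $\h$. In
characteristic zero, Galois conjugation on an irreducible factor does not change their classes. So the first claim follows from
the main theorem of \cite{EW1}. For a Weyl group, $\h$ is the reduction of the root lattice, and the second claim follows from
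the description of the $p$-canonical basis in \cite{JW}.
\end{proof}

For example, by \cite{BG} the projective functors on the principal block of category $\mathcal{O}$ form a categorification of
the Weyl group. So Soergel's description of their minimal quotient can be deduced from the classification of projective functors
alone.

\subsection{Simple transitive $2$-representations}\label{s4.2}

\begin{corollary}\label{corsimple}
Let $\cC$ be a categorification of $(W,S)$, and let $\h$ be as in Theorem~\ref{thmmain}. Pulling back along $\V$ gives a
bijection between the equivalence classes of simple transitive $2$-representations of $\cS_\h$ and those of $\cC$.
\end{corollary}

\begin{proof}
Combine Theorem~\ref{thmmain} with Lemma~\ref{lemsimple}.
\end{proof}

In particular, the classification results of \cite{MMMTZ} hold for every categorification of a Weyl group over $\mathbb{C}$.

\subsection{Other reflection groups}\label{s4.3}

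Let $G$ be a complex reflection group which is not real, and let $S$ be any generating set of reflections of order two.
By Lemma~\ref{lemrefl}, the pair $(G,S)$ is not a Coxeter system. Hence it has no categorification when $|G|$ is invertible in
$\Bbbk$. The same applies to the symmetric group $S_3$ with all three transpositions as generators. For this pair Gobet and Thiel
showed in \cite{GT} that the bimodules $R\otimes_{R^t}R$ generate a category whose Grothendieck ring has rank larger than six.
Theorem~\ref{thmmain} shows that no other construction gives $\Z S_3$ with these generators.

\subsection{Unequal parameters}\label{s4.4}

Let $(W,S)$ be a finite Coxeter system and let $\lambda:S\to\Z_{>0}$ be a weight function. The corresponding Hecke algebra
over $\Z[v,v^{-1}]$ has Kazhdan--Lusztig generators $c_s$, see \cite{Lu}. They satisfy
$c_s^2=(v^{\lambda(s)}+v^{-\lambda(s)})c_s$ and specialize to $1+s$ at $v=1$.

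By a {\em graded finitary} $2$-category we mean one with a grading shift $\langle1\rangle$, compatible with composition, which
satisfies the conditions of Subsection~\ref{s1.1} with two changes. The indecomposable $1$-morphisms are counted up to shift,
and the spaces $\bigoplus_i\Hom(\rF,\rH\langle i\rangle)$ are required to be finite dimensional.

\begin{corollary}\label{corunequal}
Assume that $|W|$ is invertible in $\Bbbk$. Suppose that the Hecke algebra with weight function $\lambda$ is the Grothendieck ring
of a graded finitary $2$-category in which each $c_s$ is the class of an indecomposable self-adjoint $1$-morphism. Then $\lambda$
is constant on each irreducible factor of $W$.
\end{corollary}

\begin{proof}
Forgetting the grading gives a categorification $\cC$ of $(W,S)$, by \cite{GG}. The $2$-ideal $\cN$ is homogeneous, since it
consists of all $\varphi$ for which $\rT\varphi\rT$ is radical. So $\cC/\cN\simeq\cS_\h$ is graded, and so is
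$C=\End(\one)$. Let $\xi_s$ be a coroot of $s$, regarded as a linear form on $\m$ which vanishes on $\m^2$.

The multiplicity space of $\rB_s$ in $\rB_s\rB_s$ is $C/(\m\cap C^s)C$. For $b\in\m$, the $2$-morphism $\rB_sb\rB_s$ acts on it as
$\xi_s(b)$ times a fixed non-zero nilpotent operator. This space is two-dimensional and lies in degrees $\pm\lambda(s)$. Hence every
homogeneous $b\in\m$ with $\xi_s(b)\neq0$ has degree $\pm2\lambda(s)$.

The endomorphisms of $\one$ which factor through $\add\rB_t$ form the ideal $\delta_tC$, which is therefore homogeneous. So there is
a homogeneous $b\in\m$ whose image in $\m/\m^2$ is a root of $t$. Then $\xi_t(b)\neq0$. If $m_{st}\geq3$, then also
$\xi_s(b)\neq0$, by Lemma~\ref{lemrefl}. Hence $\lambda(s)=\lambda(t)$.
\end{proof}

No assumption is made here on the basis which is categorified. Elias and Williamson obtain categorifications with unequal
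parameters in \cite{EW2}, using an exotic grading in special characteristic. Corollary~\ref{corunequal} shows that, in the
finitary setting, the characteristic has to divide $|W|$.

\subsection{The assumptions}\label{s4.5}

The indecomposability of $\rB_s$ is needed. Without it, the category of finite dimensional $G$-graded vector spaces would
categorify every pair $(G,S)$.

The passage to the minimal quotient is needed. Replace $C$ in Subsection~\ref{s1.4} by $R/\mathfrak{a}R$, where
$\mathfrak{a}=(R^W_+)^2$. The proof of Lemma~\ref{lemred} shows that we again get a categorification of $(W,S)$. Its
$2$-ideal $\cN$ is non-zero.

The assumption on the characteristic is needed. Let $G$ have order two and let $\operatorname{char}\Bbbk=2$. Take the
finite dimensional $\Bbbk G$-modules with their usual tensor product, and let $\rB_s$ be the regular module. This is a categorification
with $\End(\one)=\Bbbk$. So none of its quotients is a $2$-category of Soergel bimodules over a two-dimensional algebra.

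\begin{thebibliography}{MMMTZ}
\bibitem[AM]{AM} T.~Agerholm, V.~Mazorchuk; On selfadjoint functors satisfying polynomial relations.
J. Algebra {\bf 330} (2011), 448--467.
\bibitem[BG]{BG} J.~Bernstein, S.~Gelfand; Tensor products of finite- and infinite-dimensional representations of semisimple Lie
algebras. Compositio Math. {\bf 41} (1980), 245--285.
\bibitem[Bo]{Bo} N.~Bourbaki; Groupes et alg\`ebres de Lie, Chapitres 4, 5 et 6. Hermann, Paris, 1968.
\bibitem[CR]{CR} J.~Chuang, R.~Rouquier; Derived equivalences for symmetric groups and $\mathfrak{sl}_2$-categorification.
Ann. of Math. (2) {\bf 167} (2008), 245--298.
\bibitem[EW1]{EW1} B.~Elias, G.~Williamson; The Hodge theory of Soergel bimodules. Ann. of Math. (2) {\bf 180} (2014), 1089--1136.
\bibitem[EW2]{EW2} B.~Elias, G.~Williamson; Gradings on the Hecke category, and categorification with unequal parameters. Preprint.
\bibitem[GT]{GT} T.~Gobet, A.-L.~Thiel; On generalized categories of Soergel bimodules in type $A_2$.
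C. R. Math. Acad. Sci. Paris {\bf 356} (2018), 258--263.
\bibitem[GW]{GW} T.~Goertzen, G.~Williamson; Kazhdan--Lusztig basis and optimization. Preprint arXiv:2604.18894.
\bibitem[GG]{GG} R.~Gordon, E.~Green; Graded Artin algebras. J. Algebra {\bf 76} (1982), 111--137.
\bibitem[Hu]{Hu} J.~Humphreys; Reflection groups and Coxeter groups. Cambridge University Press, 1990.
\bibitem[JW]{JW} L.~T.~Jensen, G.~Williamson; The $p$-canonical basis for Hecke algebras. Contemp. Math. {\bf 683} (2017), 333--361.
\bibitem[KW]{KW} D.~Kazhdan, H.~Wenzl; Reconstructing monoidal categories. Adv. Soviet Math. {\bf 16}, Part 2 (1993), 111--136.
\bibitem[KMMZ]{KMMZ} T.~Kildetoft, M.~Mackaay, V.~Mazorchuk, J.~Zimmermann; Simple transitive $2$-representations of small quotients
of Soergel bimodules. Trans. Amer. Math. Soc. {\bf 371} (2019), 5551--5590.
\bibitem[Li]{Li} N.~Libedinsky; Sur la cat\'egorie des bimodules de Soergel. J. Algebra {\bf 320} (2008), 2675--2694.
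\bibitem[LW]{LW} I.~Losev, B.~Webster; On uniqueness of tensor products of irreducible categorifications.
Selecta Math. {\bf 21} (2015), 345--377.
\bibitem[Lu]{Lu} G.~Lusztig; Hecke algebras with unequal parameters. CRM Monograph Series {\bf 18}, Amer. Math. Soc., 2003.
\bibitem[MMMTZ]{MMMTZ} M.~Mackaay, V.~Mazorchuk, V.~Miemietz, D.~Tubbenhauer, X.~Zhang; Simple transitive $2$-representations of
Soergel bimodules for finite Coxeter types. Proc. Lond. Math. Soc. {\bf 126} (2023), 1585--1655.
\bibitem[MM1]{MM1} V.~Mazorchuk, V.~Miemietz; Cell $2$-representations of finitary $2$-categories.
Compositio Math. {\bf 147} (2011), 1519--1545.
\bibitem[MM2]{MM2} V.~Mazorchuk, V.~Miemietz; Endomorphisms of cell $2$-representations. Preprint arXiv:1207.6236.
\bibitem[MM3]{MM3} V.~Mazorchuk, V.~Miemietz; Morita theory for finitary $2$-categories. Quantum Topol. {\bf 7} (2016), 1--28.
\bibitem[MM4]{MM4} V.~Mazorchuk, V.~Miemietz; Transitive $2$-representations of finitary $2$-categories.
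Trans. Amer. Math. Soc. {\bf 368} (2016), 7623--7644.
\bibitem[So1]{So1} W.~Soergel; Kategorie $\mathcal{O}$, perverse Garben und Moduln \"uber den Koinvarianten zur Weylgruppe.
J. Amer. Math. Soc. {\bf 3} (1990), 421--445.
\bibitem[So2]{So2} W.~Soergel; The combinatorics of Harish-Chandra bimodules. J. Reine Angew. Math. {\bf 429} (1992), 49--74.
\bibitem[So3]{So3} W.~Soergel; Kazhdan-Lusztig-Polynome und unzerlegbare Bimoduln \"uber Polynomringen.
J. Inst. Math. Jussieu {\bf 6} (2007), 501--525.
\bibitem[Sol]{Sol} L.~Solomon; The orders of the finite Chevalley groups. J. Algebra {\bf 3} (1966), 376--393.
\bibitem[Wi]{Wi} G.~Williamson; Singular Soergel bimodules. Int. Math. Res. Not. 2011, no. 20, 4555--4632.
\end{thebibliography}

\end{document}
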